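\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}

\title{The sharp scalar curvature estimate for K\"ahler Ricci solitons and flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{dummy}{Dummy}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\theoremstyle{plain}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{proposition}[dummy]{Proposition}

\begin{document}

\maketitle

\begin{abstract}
We prove that a shrinking K\"ahler Ricci soliton of complex dimension $n$ and Gaussian density $\Theta$ has scalar curvature at most $C\sqrt n/\Theta$, where $C$ is an absolute constant. The soliton may be any complete manifold or compact orbifold. The same quantity bounds the Type I constant of every finite time singularity of the K\"ahler Ricci flow. Both the power of $\Theta$ and the factor $\sqrt n$ are optimal. We also show that the largest scalar curvature of a soliton on a Fano $n$-fold lies between $2^{n/2}/7$ and $C(3n)^{4n}$. The proof rests on a monotonicity formula and an entropy inequality for one-forms, and uses no compactness argument.
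\end{abstract}

\section{Introduction}

Consider the Ricci flow
\begin{equation}\label{eq-flow}
\partial_t g=-2\ric(g)
\end{equation}
on a K\"ahler manifold of complex dimension $n$. Its finite time singularities are modelled on shrinking solitons.

\begin{definition}
A {\it shrinking K\"ahler Ricci soliton} is a complete connected K\"ahler manifold, or a compact connected K\"ahler orbifold, with a function $f$ such that
\begin{equation}\label{eq-soliton}
\ric+\nabla^2f=\tfrac12 g,\qquad R+|\nabla f|^2=f .
\end{equation}
Its {\it Gaussian density} \cite{CHI} is $\Theta=(4\pi)^{-n}\int e^{-f}dV$.
\end{definition}

Here $R$ is the Riemannian scalar curvature, which is nonnegative \cite{Chen}. The number $\log\Theta$ is Perelman's entropy of the soliton.

Cao and Sesum \cite{CS} showed that compact solitons subconverge to orbifold solitons if their entropy and Ricci curvature are bounded below and their curvature is bounded in the scale invariant integral norm. Their proof begins by bounding the scalar curvature, the potential and the diameter in terms of the entropy, following Perelman's argument for the Fano flow \cite{ST}. Such bounds are the first step in the compactness theory of solitons, and they have since been extended a long way. Guo, Phong, Song and Sturm \cite{GPSS} obtained bounds depending only on $n$ for solitons on Fano manifolds, and Zhang \cite{Zhang} bounded the entropy of all smooth complete solitons. Recently Jian and Song \cite{JS} proved that $(T-t)R$ is bounded at every finite time singularity of a compact K\"ahler Ricci flow. Li and Zhang \cite{LZ} then proved $R\le C_n$ on every smooth complete soliton, improving a subquadratic bound of Esparza and Zhang \cite{EZ}.

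The constants in \cite{JS} and \cite{LZ} are obtained from compactness arguments, and are not explicit in the dimension or in the entropy. The aim of this paper is to find their true size. Throughout, $C,C_0,C_1$ denote {\it absolute} constants. In particular they do not depend on $n$.

\begin{theorem}\label{thm-soliton}
Every shrinking K\"ahler Ricci soliton of complex dimension $n$ satisfies
$$R\le \frac{C\sqrt n}{\Theta}.$$
\end{theorem}

Self-similarity is not needed. For a flow on a compact manifold with maximal time $T<\infty$, Perelman's entropy $\mu(g(t),T-t)$ is nonpositive and nondecreasing in $t$ \cite{Perelman}. Let $\mu_T$ be its limit as $t\to T$.

\begin{theorem}\label{thm-flow}
Let $g(t)$, $0\le t<T<\infty$, be a maximal solution of (\ref{eq-flow}) on a compact K\"ahler manifold of complex dimension $n$, with arbitrary initial K\"ahler metric. There is a constant $B$, depending on the flow, such that
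$$R(x,t)\le \frac{C\sqrt n\;e^{-\mu_T}}{T-t}+B\qquad\text{for all } (x,t).$$
\end{theorem}

In the compact case we obtain all the bounds with which \cite{CS} begins, and a Myers type theorem.

\begin{corollary}\label{cor-compact}
A compact shrinking K\"ahler Ricci soliton, possibly an orbifold, satisfies
$$|\nabla f|^2\le f\le \frac{C\sqrt n}{\Theta},\qquad \diam\le \frac{C\,n^{1/4}}{\sqrt\Theta}.$$
If it is a manifold, then $R\le C(3n)^{4n}$.
\end{corollary}

Apart from the value of $C$, the dependence on $n$ and $\Theta$ cannot be improved.

\begin{theorem}\label{thm-examples}
Let $n\ge1$.
\begin{enumerate}
\item[(a)] The Fubini--Study soliton on $\mathbb{CP}^n$ has $\Theta R\ge\sqrt n/e$.
\item[(b)] There are compact orbifold solitons of dimension $n$ with $\Theta\to0$ and
$$\Theta\max R\longrightarrow \frac{e^{1-n}n^n}{(n-1)!}\ \ge\sqrt n .$$
\item[(c)] There is a soliton on a smooth toric Fano $n$-fold with $\max R\ge 2^{n/2}/7$.
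\end{enumerate}
\end{theorem}

Part (a) shows that the factor $\sqrt n$ is needed in Theorems \ref{thm-soliton} and \ref{thm-flow}. Part (b) shows that Theorem \ref{thm-soliton} stays sharp as $\Theta\to 0$, in every fixed dimension. By (c), the constant $C_n$ of \cite{GPSS,LZ} must grow at least exponentially. The K\"ahler condition is essential, since the round sphere $S^{2n}$ has $R=n$ and $\Theta\ge 2/e$.

The results are quantitative: on manifolds, the existence of some bound is due to the authors cited above. We do not find the best value of $C$, we do not close the gap between $2^{n/2}$ and $(3n)^{4n}$, and we say nothing about the full curvature tensor.

The idea of measuring $d^cU$ modulo closed forms against the conjugate heat kernel, where $U$ is a Ricci potential, is due to Jian and Song \cite{JS}. It was adapted to solitons in \cite{LZ}. Both papers iterate over scales, using a weighted Bochner vanishing argument on limit spaces. We use the same energy, but replace the limits and the iteration by the following steps.

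\begin{enumerate}
\item On any Ricci flow, a one-form that is coclosed and almost parallel forces the entropy to drop at rate almost $1/2$ per unit of $\log\tau$, where $\tau$ is backward time.
\item After an explicit correction, the energy of Jian and Song becomes a monotone quantity $\Phi(\tau)$. It is bounded below by $(T-t_0)^2R_0$, where $R_0=R(x_0,t_0)$ is the scalar curvature at the base point.
\item Combining $d^cU$ with the heat kernel, we construct a coclosed form $\zeta$ with $\|\zeta\|^2\approx\Phi$. It is almost closed for $n/R_0\ll\tau\ll\Phi$, and the growth of $\Phi$ controls its derivative.
\item Integrating over this range shows that the entropy drops by at least $\log\big((T-t_0)R_0/\sqrt n\big)-C$.
\end{enumerate}

\section{Perelman's functional and the conjugate heat kernel}\label{sec-entropy}

We work with a flow (\ref{eq-flow}) that either lives on a compact manifold or orbifold, or is the self-similar flow of a complete noncompact soliton. Write $\Box=\partial_t-\Delta$. Fix a base point $(x_0,t_0)$, with $x_0$ a smooth point, and put $\tau=t_0-t$. The conjugate heat kernel based there is a probability measure
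$$d\nu_\tau=(4\pi\tau)^{-n}e^{-\varphi}\,dV_{g(t)} .$$
We denote the norms of $L^2(\nu_\tau)$ and $L^1(\nu_\tau)$ by $\|\cdot\|$ and $\|\cdot\|_1$. All two-tensors, including skew ones, carry the tensor norm. Define
$$\N=\int\varphi\,d\nu_\tau-n,\qquad \W=\int\big(\tau(|\nabla\varphi|^2+R)+\varphi-2n\big)\,d\nu_\tau,$$
$$r=\int R\,d\nu_\tau,\qquad S=\ric+\nabla^2\varphi-\frac{g}{2\tau},$$
and
\begin{equation}\label{eq-q}
q=\N-\W=n-\tau\|\nabla\varphi\|^2-\tau r .
\end{equation}

We use the following known facts.
\begin{enumerate}
\item[(H1)] $\W\le\N\le0$, $\ \frac{d}{d\tau}(\tau\N)=\W$ and $\frac{d}{d\tau}\W=-2\tau\|S\|^2$. In particular $q\ge0$ and $r\le n/\tau$.
\item[(H2)] If $u\ge0$, $\|u\|=1$ and $\nabla u\in L^2(\nu_\tau)$, then
$$1-\|u\|_1^2\le2\tau\|\nabla u\|^2,\qquad \int u^2\log u^2\,d\nu_\tau\le4\tau\|\nabla u\|^2 .$$
\item[(H3)] $\frac{d}{d\tau}r=-2\|\ric\|^2$ and $\liminf_{\tau\to0}r\ge R(x_0,t_0)$.
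\item[(H4)] On a compact space $\W(\tau)\ge\mu(g(t_0-\tau),\tau)$. On the flow of a soliton $\W\ge\log\Theta$.
\end{enumerate}

On compact manifolds these are due to Perelman \cite{Perelman} and to Hein and Naber \cite{HN}; see also \cite{Bamler}. Fact (H3) follows from $\Box R=2|\ric|^2$ and the identity $\frac d{dt}\int u\,d\nu=\int\Box u\,d\nu$. The proofs use only the maximum principle, integration by parts and the local heat kernel expansion at $x_0$, so they apply on compact orbifolds. On a compact soliton, the second half of (H4) follows from the first by letting $\tau\to\infty$, because $\W$ is nonincreasing and $\mu(g,1)=\log\Theta$ \cite{CN}.

On noncompact solitons no curvature bound is assumed, and the derivative formulas hold in integrated form. The necessary theory is due to Li and Wang \cite{LW1,LW2} and is collected in \cite[Section 2]{LZ}. In particular $\ric$, $\nabla\varphi$ and $\nabla^2\varphi$ are square integrable for $d\nu_\tau\,d\tau$ on compact intervals of $\tau>0$ \cite[Lemma 2.4]{LZ}. Fact (H3) follows from \cite[Lemma 2.1]{LZ} and $R\ge0$. For the formula for $d\W/d\tau$, let $H$ be the kernel and $v=\tau(2\Delta\varphi-|\nabla\varphi|^2+R)+\varphi-2n$. Then $v\le0$ and $\int v\,d\nu_\tau=\W$, and Perelman's identity reads $\Box^*(vH)=-2\tau|S|^2H$. It suffices to integrate this identity against the cutoff functions $\chi_j\to1$ of \cite[Lemma 3]{LW1}, which satisfy $\sup|\Box\chi_j|\to0$.

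\section{An entropy inequality for one-forms}

This section is purely Riemannian and concerns a single time slice. Let $\dv_\varphi\zeta=\dv\,\zeta-\langle d\varphi,\zeta\rangle$. Write $\Sym\nabla\zeta$ and $\Alt\nabla\zeta$ for the symmetric and skew parts of $\nabla\zeta$. The skew part is $\frac12d\zeta$.

\begin{lemma}\label{lem-oneform}
Let $\zeta\ne0$ be a smooth one-form with $\dv_\varphi\zeta=0$, and suppose $\zeta,\nabla\zeta,S\in L^2(\nu_\tau)$. Put
$$a=\frac{\sqrt{2\tau}\,\|\Alt\nabla\zeta\|}{\|\zeta\|},\qquad K=\frac{2\tau\|\nabla\zeta\|^2}{\|\zeta\|^2}.$$
Then
\begin{equation}\label{eq-oneform}
\big(2\tau\|S\|+2a\big)^2\ge\max\{1-K,\ e^{-2K}\}.
\end{equation}
\end{lemma}

\begin{proof}
Normalize $\|\zeta\|=1$. For any one-form $\psi$, commuting derivatives and using $\dv_\varphi\zeta=0$ gives
\begin{equation}\label{eq-bochner}
\dv_\varphi(\nabla_\psi\zeta)=\nabla_i\psi_j\nabla_j\zeta_i+(\ric+\nabla^2\varphi)(\zeta,\psi).
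\end{equation}
Take $\psi=\zeta/u$, where $u=(|\zeta|^2+\epsilon^2)^{1/2}$ and $\epsilon>0$. Write the matrix $(\nabla_i\zeta_j)$ as $\Sigma+A$, with $\Sigma$ symmetric and $A$ skew. Let $P=I-u^{-2}\zeta\otimes\zeta$, so that $0\le P\le I$. The matrix $\Sigma A+A\Sigma$ is skew, and hence
$$\nabla_i\psi_j\nabla_j\zeta_i=\frac1u\,\tr\big(P(\Sigma+A)^2\big)=\frac1u\big(\tr(P\Sigma^2)+\tr(PA^2)\big)\ge-\frac{|A|^2}{\epsilon}.$$
Now integrate (\ref{eq-bochner}) against $\nu_\tau$. On a noncompact manifold we insert distance cutoffs, whose contribution tends to zero because $|\psi|\le1$ and $\nabla\zeta\in L^2$. We get
$$\int\frac{|\zeta|^2}{u}\,d\nu_\tau\le2\tau\int|S||\zeta|\,d\nu_\tau+\frac{a^2}{\epsilon}.$$
Since $|\zeta|^2/u\ge|\zeta|-\epsilon$, letting $\epsilon\to a$ yields
\begin{equation}\label{eq-L1}
\|\zeta\|_1\le2\tau\|S\|+2a .
\end{equation}

It remains to bound $\|\zeta\|_1$ from below. Apply (H2) to $|\zeta|$, whose gradient is at most $|\nabla\zeta|$. The first inequality gives $\|\zeta\|_1^2\ge1-K$. The second, together with Jensen's inequality for the probability measure $|\zeta|^2d\nu_\tau$, gives
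$$\|\zeta\|_1\ge\exp\Big(-\int|\zeta|^2\log|\zeta|\,d\nu_\tau\Big)\ge e^{-K}.$$
Together with (\ref{eq-L1}), these prove (\ref{eq-oneform}).
\end{proof}

By (H1), $(2\tau\|S\|)^2=-2\,d\W/d\log\tau$. So if $a$ is small, the entropy drops at rate at least about $(1-K)/2$. The coefficient of $K$ here will exactly match the growth of the monotone quantity in the next section. This is what makes the final exponent sharp.

\section{A monotonicity formula and the main estimate}\label{sec-main}

Now let the flow be K\"ahler, with K\"ahler form $\omega$ and Ricci form $\rho$. Put $d^cu=-du\circ J$. For a symmetric two-tensor $Q$, let $Q^+$ and $Q^-$ be its $J$-invariant and $J$-anti-invariant parts. Since $\nabla_X(d^cu)(Y)=-\nabla^2u(X,JY)$, we have
\begin{equation}\label{eq-dc}
\Alt\nabla d^cu=(\nabla^2u)^+(J\cdot,\cdot),\qquad \Sym\nabla d^cu=-(\nabla^2u)^-(\cdot,J\cdot).
\end{equation}

Fix $T>t_0$, and put $s=T-t$, $s_0=T-t_0$ and $R_0=R(x_0,t_0)$. Thus $s=s_0+\tau$. Suppose we are given a smooth function $U$ and a closed real $(1,1)$-form $\alpha$, independent of time, such that
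\begin{equation}\label{eq-U}
dd^cU=\omega-2s\rho-\alpha,\qquad \partial_tU=-sR .
\end{equation}
Let $\hat\alpha=\alpha(\cdot,J\cdot)$, $h=\frac12\tr_g\hat\alpha$ and $Z=\frac12g-s\,\ric$. Then
\begin{equation}\label{eq-U2}
(\nabla^2U)^+=Z-\tfrac12\hat\alpha,\qquad \Delta U=n-sR-h,\qquad \Box U=-n+h .
\end{equation}
For a soliton we always take $\alpha=0$ and $U=sf$, with $f$ pulled back along the self-similar flow. The form $\alpha$ is an error term that is needed only in Section \ref{sec-flow}.

\subsection{The monotone quantity}

At each time, let $\gamma$ be the component of $d^cU$ that is orthogonal in $L^2(\nu_\tau)$ to the differentials of compactly supported functions. It is smooth and has the form $\gamma=d^cU-dw$, and $\dv_\varphi\gamma=0$. (For noncompact solitons see \cite[Lemma 2.6]{LZ}.) Put $E=\|\gamma\|$ and define
\begin{equation}\label{eq-Phi}
\Phi(\tau)=E^2-n\tau+s^2r+\mathcal E(\tau),\qquad
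\mathcal E(\tau)=2\int_0^\tau\big(E\|\nabla h\|+\|Z\|\|\hat\alpha\|\big)\,d\tau' .
\end{equation}
When $\alpha=0$, the term $\mathcal E$ vanishes.

\begin{lemma}\label{lem-monotone}
The function $\Phi$ is nondecreasing, $\Phi\ge s_0^2R_0$, and for almost every $\tau$
\begin{equation}\label{eq-monotone}
\frac{d\Phi}{d\tau}\ge2\|\Sym\nabla\gamma\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $|Z|^2=\frac n2-sR+s^2|\ric|^2$, fact (H3) gives
\begin{equation}\label{eq-Z}
\frac d{d\tau}(s^2r-n\tau)=-2\|Z\|^2 .
\end{equation}
Fix $\tau$ and write $\gamma=d^cU-dw$ at time $t_0-\tau$. Evolve $w$ forward by the heat equation, and let $\tilde\gamma=d^cU-dw$ at the later times. The Hodge Laplacian commutes with $d$ and $d^c$, so
$$\partial_t\tilde\gamma=\Delta\tilde\gamma-\ric(\tilde\gamma)+d^ch,\qquad
\Box|\tilde\gamma|^2=-2|\nabla\tilde\gamma|^2+2\langle\tilde\gamma,d^ch\rangle .$$
At each later time $\|\tilde\gamma\|\ge E$. Hence for $0<\tau'<\tau$,
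\begin{equation}\label{eq-energy}
E(\tau)^2-E(\tau')^2\ge2\int_{\tau'}^\tau\Big(\|\nabla\tilde\gamma\|^2-\int\langle\tilde\gamma,d^ch\rangle\,d\nu\Big).
\end{equation}
By (\ref{eq-dc}) and (\ref{eq-U2}),
\begin{equation}\label{eq-split}
\|\nabla\tilde\gamma\|^2=\|\Sym\nabla\tilde\gamma\|^2+\|Z-\tfrac12\hat\alpha\|^2\ge\|\Sym\nabla\tilde\gamma\|^2+\|Z\|^2-\|Z\|\|\hat\alpha\| .
\end{equation}

In the compact case $E^2$ is smooth in $\tau$. Divide (\ref{eq-energy}) by $\tau-\tau'$ and let $\tau'\to\tau$. With (\ref{eq-Z}) and (\ref{eq-split}), this gives (\ref{eq-monotone}) for every $\tau$.

In the noncompact case $\alpha=0$, and (\ref{eq-energy}) is proved in \cite[Lemma 2.6]{LZ}. We obtain
$$\Phi(\tau)-\Phi(\tau')\ge2\int_{\tau'}^\tau\|\Sym\nabla\tilde\gamma\|^2 ,$$
so $\Phi$ is nondecreasing. The form $\tilde\gamma$ tends to $\gamma$ locally in $L^2$ at the initial time. By weak lower semicontinuity of the norm, (\ref{eq-monotone}) holds wherever $\Phi$ is differentiable.

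Finally, $\liminf_{\tau\to0}\Phi\ge s_0^2R_0$ by (H3), because $E^2$ and $\mathcal E$ are nonnegative.
\end{proof}

The form $\gamma$ itself is far from closed: in flat space it is a rotation field. We correct it using the heat kernel.

\begin{lemma}\label{lem-zeta}
The form $\zeta=\tau\,d^c\varphi-\gamma$ satisfies $\dv_\varphi\zeta=0$, and
\begin{align}
\|\zeta\|^2&=\Phi-s_0^2r-\tau q+2\tau\int h\,d\nu_\tau-\mathcal E,\label{eq-norm}\\
\Alt\nabla\zeta&=\big(\tau S^++s_0\ric+\tfrac12\hat\alpha\big)(J\cdot,\cdot),\label{eq-alt}\\
\Sym\nabla\zeta&=-\tau S^-(\cdot,J\cdot)-\Sym\nabla\gamma .\label{eq-sym}
\end{align}
\end{lemma}

\begin{proof}
The field $J\nabla\varphi$ is divergence free and orthogonal to $\nabla\varphi$. Therefore $\dv_\varphi d^c\varphi=0$, which gives $\dv_\varphi\zeta=0$. It also shows that $d^c\varphi$ is orthogonal to $dw$, so
$$\int\langle d^c\varphi,\gamma\rangle\,d\nu_\tau=\int\langle\nabla\varphi,\nabla U\rangle\,d\nu_\tau=\int\Delta U\,d\nu_\tau=n-sr-\int h\,d\nu_\tau .$$
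By (\ref{eq-q}), $\tau^2\|\nabla\varphi\|^2=n\tau-\tau q-\tau^2r$. Expanding the square,
$$\|\zeta\|^2=E^2-n\tau+(2\tau s-\tau^2)\,r-\tau q+2\tau\int h\,d\nu_\tau .$$
Since $2\tau s-\tau^2=s^2-s_0^2$, this is (\ref{eq-norm}). For the last two formulas, substitute $\nabla^2\varphi=S-\ric+g/2\tau$ in (\ref{eq-dc}) and use (\ref{eq-U2}).
\end{proof}

\subsection{The scalar curvature at the base point}

\begin{proposition}\label{prop-main}
Let $\tau_1>0$ and $L=-\W(\tau_1)$. Assume that for $0<\tau\le\tau_1$
\begin{equation}\label{eq-small}
R\ge-\frac n{\tau_1},\qquad \|\hat\alpha\|\le1,\qquad \mathcal E+2\tau\|h\|_1\le\tau .
\end{equation}
If $R_0>n/\tau_1$, then
\begin{equation}\label{eq-alternative}
s_0R_0\le C\sqrt n\,e^{L}\qquad\text{or}\qquad R_0\le n\,e^{C(1+L)}\,\frac{\Phi(\tau_1)}{\tau_1^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau_*=n/R_0<\tau_1$. We work on $[\tau_*,\tau_1]$ with the variable $\sigma=\log\tau$, and a prime denotes $d/d\sigma$. Put
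$$y=\log\frac\Phi\tau,\qquad k=\frac{\Phi'}{\Phi}\ge0,\qquad b=\frac{2\tau\|\ric\|^2}{R_0},\qquad \delta=e^{-y}+\frac{\tau_*}{\tau}+b .$$
Thus $y'=k-1$ almost everywhere.

\medskip
{\it Step 1: a truncated entropy.} Let $\mathcal H=\min\{-\W,\,1-\N\}$. It is absolutely continuous and nondecreasing, with $0\le\mathcal H\le L$. By (H1), $-\N'=q$ and $-\W'=2\tau^2\|S\|^2$. Where $q<1$ we have $\mathcal H=-\W$. Where $q\ge1$ we have $\mathcal H=1-\N$, and so $\mathcal H'=q\ge1$ almost everywhere on that set. Consequently, at almost every point where $\mathcal H'<1$,
\begin{equation}\label{eq-good}
q<1\qquad\text{and}\qquad 2\tau^2\|S\|^2=\mathcal H'<1 .
\end{equation}

\medskip
{\it Step 2: the differential inequality.} We claim that at almost every point where $k\le2$,
\begin{equation}\label{eq-key}
2\mathcal H'+C_0\sqrt\delta\ \ge\ \max\{1-k,\ e^{-4}\}.
\end{equation}
We take $C_0\ge2$. The claim is then trivial if $\mathcal H'\ge1$ or $\delta\ge1/4$, so assume (\ref{eq-good}) and $\delta<1/4$.

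From $\Phi\ge s_0^2R_0$ and $r\le n/\tau$ we get
$$s_0^2r\le\frac{\tau_*}\tau\Phi,\qquad 2\tau s_0^2\|\ric\|^2\le b\,\Phi .$$
By Lemma \ref{lem-monotone}, $2\tau\|\Sym\nabla\gamma\|^2\le k\Phi$. Also $\tau\le\delta\Phi$. Substituting these bounds, (\ref{eq-small}) and (\ref{eq-good}) into Lemma \ref{lem-zeta} gives
$$\|\zeta\|^2\ge\Phi-\frac{\tau_*}{\tau}\Phi-2\tau\ge(1-2\delta)\Phi,$$
$$\sqrt{2\tau}\,\|\Alt\nabla\zeta\|\le2\sqrt\tau+\sqrt{b\Phi}\le3\sqrt{\delta\Phi},$$
$$\sqrt{2\tau}\,\|\Sym\nabla\zeta\|\le\sqrt\tau+\sqrt{k\Phi}\le(\sqrt\delta+\sqrt k)\sqrt\Phi .$$
So Lemma \ref{lem-oneform} applies to $\zeta$, with $a\le C\sqrt\delta$ and $K\le k+C\sqrt\delta$. Since $(2\tau\|S\|)^2=2\mathcal H'<2$, inequality (\ref{eq-oneform}) gives
$$2\mathcal H'+C\sqrt\delta\ge\max\{1-k,\ e^{-2k}\}.$$
As $k\le2$, this implies (\ref{eq-key}).

\medskip
{\it Step 3: the errors are integrable.} By (H1), (H3) and (\ref{eq-small}),
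$$\int_{\log\tau}^{\log\tau_1}b\,d\sigma=\frac{r(\tau)-r(\tau_1)}{R_0}\le\frac{2\tau_*}{\tau}.$$
Apply the Cauchy--Schwarz inequality on consecutive unit intervals of $\sigma$, starting at $\log\tau_*$, and sum the geometric series. This gives $\int\sqrt b\,d\sigma\le C$. Therefore the nonnegative function
$$F=2\mathcal H'+C_0\big(\sqrt{\tau_*/\tau}+\sqrt b\,\big)$$
satisfies
\begin{equation}\label{eq-F}
\int_{\log\tau_*}^{\log\tau_1}F\,d\sigma\le2L+C .
\end{equation}
Let $C_1=e^4C_0$. The right side of (\ref{eq-key}) is at least $e^{-4}$, so we may rewrite (\ref{eq-key}) as
\begin{equation}\label{eq-key2}
F\ge\big(1-C_1e^{-y/2}\big)_+\max\{1-k,\ e^{-4}\}\qquad\text{a.e. on }\{k\le2\}.
\end{equation}

\medskip
{\it Step 4: integration.} Let $y_0=2\log(2C_1)$. There are two cases.

Suppose first that $y(\tau_2)\le y_0$ for some $\tau_2\in[\tau_*,\tau_1]$. Define
$$G(z)=\int_0^z\big(1-C_1e^{-x/2}\big)_+\,dx .$$
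This function is $C^1$, nondecreasing and $1$-Lipschitz, with $z-C\le G(z)\le z_+$. By (\ref{eq-key2}),
$$(G\circ y)'=\big(1-C_1e^{-y/2}\big)_+(k-1)\ge-F$$
almost everywhere; where $k>2$ this is trivial. Since $y+\sigma=\log\Phi$ is nondecreasing, so is $G\circ y+\sigma$. Its increments are therefore at least the integrals of its derivative, and (\ref{eq-F}) gives
$$y(\tau_*)-C\le G(y(\tau_*))\le G(y(\tau_2))+2L+C\le y_0+2L+C .$$
On the other hand $e^{y(\tau_*)}\ge s_0^2R_0/\tau_*=s_0^2R_0^2/n$. This proves the first alternative in (\ref{eq-alternative}).

Suppose now that $y>y_0$ on all of $[\tau_*,\tau_1]$. Then (\ref{eq-key2}) gives $F\ge e^{-4}/2$ almost everywhere on $\{k\le2\}$. Hence $k-1\ge1-4e^4F$ almost everywhere. Integrating, and using $y(\tau_*)>0$,
$$\log\frac{\Phi(\tau_1)}{\tau_1}\ge\log\frac{\tau_1}{\tau_*}-C(1+L).$$
This is the second alternative.
\end{proof}

\section{K\"ahler Ricci solitons}

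\begin{proof}[Proof of Theorem \ref{thm-soliton}]
Take the self-similar flow with $s_0=1$, so that $g(t_0)$ is the given metric. The function $U=sf$ satisfies (\ref{eq-U}) with $\alpha=0$. It also satisfies
$$|\nabla U|^2+s^2R=U,\qquad \int U\,d\nu_\tau=f(x_0)+n\tau ;$$
see \cite[Lemma 2.5]{LZ} for the noncompact case. Since $E\le\|\nabla U\|$,
$$\Phi\le\|\nabla U\|^2+s^2r-n\tau=f(x_0)\qquad\text{for all }\tau .$$
The hypotheses (\ref{eq-small}) hold for every $\tau_1$, and $L\le-\log\Theta$ by (H4). If $R_0>0$, then for large $\tau_1$ we have $R_0>n/\tau_1$ and the second alternative in (\ref{eq-alternative}) fails. Hence $R_0\le C\sqrt n/\Theta$. On an orbifold the bound extends to the singular points by continuity.
\end{proof}

On a compact soliton let $\Lambda=\max f$. From (\ref{eq-soliton}) and $R\ge0$ we have $\max R=\Lambda$ and $|\nabla f|^2\le f$. Also $\Delta f-|\nabla f|^2=n-f$, so the mean of $f$ with respect to $e^{-f}dV$ is $n$. In particular $\Lambda\ge n$.

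\begin{proof}[Proof of Corollary \ref{cor-compact}]
The bound on $f$ is now Theorem \ref{thm-soliton}. For the diameter, take a minimizing geodesic of length $D$ between smooth points; it avoids the orbifold singularities. The second variation formula with the test function $\psi(x)=\sin(\pi x/D)$ gives
$$\frac{(2n-1)\pi^2}{2D}\ge\int_0^D\psi^2\big(\tfrac12-f''\big)\,dx=\frac D4-\int_0^D(\psi^2)''f\,dx\ge\frac D4-\frac{2\pi\Lambda}{D}.$$
Thus $D^2\le(8\pi+4\pi^2)\Lambda$.

For the last assertion we need an explicit form of the entropy bound of \cite{GPSS,Zhang}, which we get by counting sections. Let $X$ be the underlying Fano manifold. By the theorem of Angehrn and Siu \cite{AS}, $-m_0K_X$ is globally generated for $m_0=n(n+1)/2$. Hence $-mK_X$ is very ample for $m=(n+2)m_0-1\le3n^3$ \cite[Section 1.8]{Laz}.

The soliton vector field acts diagonalizably on $H^0(X,-lK_X)$ with real weights $\lambda$. By the Duistermaat--Heckman asymptotics (see \cite{BWN}), the measures $l^{-n}\sum\delta_{\lambda/l}$ converge to the image of $(4\pi)^{-n}dV$ under $f-n$. We normalize the weights as follows. Let $p$ be a minimum point of $f$, and let $w_1,\dots,w_n\ge0$ be the eigenvalues of $2\nabla^2f(p)$ as a Hermitian form. An eigensection with leading term $z^I(\partial_1\wedge\dots\wedge\partial_n)^{l}$ at $p$ then has weight $\sum_i(I_i-l)w_i$.

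Very ampleness provides eigensections $e_0,\dots,e_n$ of $-mK_X$ with leading terms $1,z_1,\dots,z_n$ at $p$. Their monomials of degree $j$ are $\binom{j+n}{n}$ linearly independent sections of $-jmK_X$, and all have weight at most $0$. Letting $j\to\infty$,
$$(4\pi)^{-n}\,\mathrm{Vol}\{f\le n\}\ge\frac1{n!\,m^n},\qquad\text{so}\qquad\Theta\ge\frac{e^{-n}}{n!\,m^n}.$$
Theorem \ref{thm-soliton} and $n!\le e\sqrt n\,(n/e)^n$ now give $R\le Cn\,3^nn^{4n}\le C(3n)^{4n}$.
\end{proof}

\section{Finite time singularities}\label{sec-flow}

In this section we prove Theorem \ref{thm-flow}. The letter $B$ denotes constants that depend on the flow but not on the base point. The task is to choose $U$ and $\alpha$ so that (\ref{eq-small}) holds.

The class $[\omega-2s\rho]$ does not depend on $t$, and it is the limiting class of the flow. By the transcendental base point free theorem of Hacon and Xie \cite[Theorem 1.4]{HX}, it contains a form $\theta=\pi^*\omega_Y$. Here $\pi:X\to Y$ is a holomorphic map from the underlying manifold onto a compact normal K\"ahler space, and $\omega_Y$ is a K\"ahler form on $Y$. Choose $U_0$ with $dd^cU_0=\omega-2T\rho-\theta$ at $t=0$, and extend it by $\partial_tU_0=-sR$. Since $\partial_t\omega=-2\rho$ and $\partial_t\rho=\frac12dd^cR$, the pair $(U_0,\theta)$ satisfies (\ref{eq-U}). The maximum principle gives
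\begin{equation}\label{eq-schwarz}
\theta\le B\omega,\qquad|\nabla U_0|\le B,\qquad R\ge-B ;
\end{equation}
see \cite[Proposition 2.1 and Lemma 4.1]{JS}.

Call a function on $X$ {\it basic} if it is pulled back from $Y$ and is locally a smooth function of $z$, where $z$ is the composition of $\pi$ with a local embedding of $Y$ in $\mathbb C^N$. The components of $z$ are holomorphic, so $\Box z=0$. By (\ref{eq-schwarz}), on relatively compact charts,
\begin{equation}\label{eq-z}
|\nabla z|\le B,\qquad\Box|\nabla z|^2=-2|\nabla^2z|^2 .
\end{equation}
In particular, the gradient, the Laplacian and $dd^c$ of a fixed basic function are bounded on $X\times[0,T)$.

Each point of $Y$ has neighbourhoods $V'\Subset V$ and basic functions $p$ and $\xi$ with the following properties:
\begin{itemize}
\item $dd^cp=\theta$ over $V$;
\item $0\le\xi\le1$, $\xi=0$ over $V'$, and $\xi=1$ over a neighbourhood of $Y\setminus V$.
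\end{itemize}
Finitely many of the sets $V'$ cover $Y$. Given $x_0$, choose one that contains $\pi(x_0)$, and put
$$U=U_0+p,\qquad\alpha=\theta-dd^cp .$$
Then (\ref{eq-U}) holds, $|\nabla U|+|\hat\alpha|\le B$, and $\alpha$ vanishes over $V$.

\begin{lemma}\label{lem-errors}
For $0<\tau\le t_0$ we have $\|\hat\alpha\|^2+\|h\|^2\le B\tau^3$ and $\mathcal E\le B\tau^2$.
\end{lemma}

\begin{proof}
For $j=2,4,6$,
$$\frac d{d\tau}\int\xi^j\,d\nu_\tau=\int\Delta\xi^j\,d\nu_\tau\le B\int\xi^{j-2}\,d\nu_\tau .$$
Since $\xi(x_0)=0$, three integrations give $\nu_\tau\{\xi=1\}\le B\tau^3$. This proves the first estimate.

Next, choose finitely many basic functions $\chi$, each supported over a chart and inside $\{\xi=1\}$, such that $\sum\chi^2\ge1$ over $Y\setminus V$. On each chart, $h$ is a combination of the functions $\langle\nabla z^i,\nabla\bar z^j\rangle$ with coefficients smooth in $z$. Hence $|\nabla h|\le B(1+|\nabla^2z|)$ there. By (\ref{eq-z}),
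$$\Box\big(\chi^2|\nabla z|^2\big)\le-\chi^2|\nabla^2z|^2+B\,\mathbf 1_{\{\xi=1\}} .$$
Integrating against $\nu$ from time $t_0-\tau$ to time $t_0$, and summing over the charts, we obtain
\begin{equation}\label{eq-gradh}
\int_0^\tau\|\nabla h\|^2\le B\tau^3 .
\end{equation}
In the same way, $\Box|\nabla U|^2=-2|\nabla^2U|^2+2\langle\nabla U,\nabla h\rangle$ gives $\int_0^\tau\|\nabla^2U\|^2\le B$. By (\ref{eq-U2}) it follows that $\int_0^\tau\|Z\|^2\le B$. Finally $E\le\|\nabla U\|\le B$, so the Cauchy--Schwarz inequality and (\ref{eq-gradh}) yield $\mathcal E\le B\tau^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
By Lemma \ref{lem-errors} and (\ref{eq-schwarz}), we can fix $\tau_1\in(0,T/2)$ so small that (\ref{eq-small}) holds for every base point with $t_0\ge T/2$. We may also require $\mu(g(T-\tau_1),\tau_1)>\mu_T-1$. By (H4) and the continuity of $\mu$, we then have $L\le1-\mu_T$ for all $t_0$ close enough to $T$. Moreover
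$$\Phi(\tau_1)\le B+T^2n/\tau_1+\tau_1 .$$
For such $t_0$, Proposition \ref{prop-main} shows that either
$$(T-t_0)R(x_0,t_0)\le C\sqrt n\,e^{-\mu_T}$$
or $R(x_0,t_0)\le B$. At times bounded away from $T$, the scalar curvature is bounded.
\end{proof}

\section{Examples}

Let $P$ be the anticanonical polytope of a toric Fano manifold or orbifold. It is cut out by affine inequalities $y_i\ge0$, where all the $y_i$ equal $1$ at one interior point $o$. Such a space carries a soliton, by Wang and Zhu \cite{WZ} for manifolds and by Shi and Zhu \cite{SZ} and Legendre \cite{Leg} for orbifolds. The moment map sends $(4\pi)^{-n}dV$ to Lebesgue measure on $P$, and $f$ becomes an affine function on $P$. This function is determined by two conditions: $e^{-f}dx$ has barycentre $o$, and $f(o)=n$. Thus
$$\Theta=\int_Pe^{-f}dx,\qquad\max R=\max_Pf=\Lambda .$$

\begin{proof}[Proof of Theorem \ref{thm-examples}]
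(a) Here $R=f=n$ and $\Theta=(n+1)^ne^{-n}/n!\ge1/(e\sqrt n)$.

\medskip
(b) Take $\mathbb{CP}^n$ with an orbifold singularity of order $p\ge2$ along a hyperplane, and let $\epsilon=1/p$. Then
$$P=\{x_i\ge0,\ u:=\textstyle\sum x_i\le n+\epsilon\},\qquad o=(1,\dots,1).$$
By symmetry $f=n-c(u-n)/\epsilon$ for some constant $c=c(\epsilon)$. With $u=n+\epsilon v$, the barycentre condition reads
$$\int_{-n/\epsilon}^1v\,e^{cv}\,(1+\epsilon v/n)^{n-1}\,dv=0 .$$
The left side is increasing in $c$. For fixed $c>0$ it tends to $e^c(c-1)/c^2$ as $\epsilon\to0$. Hence $c(\epsilon)\to1$. It follows that $\Lambda=n+cn/\epsilon\sim n/\epsilon$ and
$$\Theta=\frac{\epsilon\,e^{-n}n^{n-1}}{(n-1)!}\int_{-n/\epsilon}^1e^{cv}(1+\epsilon v/n)^{n-1}\,dv\ \sim\ \frac{\epsilon\,e^{1-n}n^{n-1}}{(n-1)!}.$$
The product has the stated limit, which is at least $\sqrt n$ because $n!\le e\sqrt n\,(n/e)^n$.

\medskip
(c) We use a tower of $\mathbb{CP}^2$-bundles. Towers of projective bundles were used by Debarre \cite{Deb} to construct Fano manifolds of high degree. Let $n=2k$, and let $P$ be the set of $y_{i,j}\ge0$, for $1\le i\le k$ and $0\le j\le2$, such that
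$$y_{i,0}+y_{i,1}+y_{i,2}=1+2y_{i+1,0}\quad(i<k),\qquad y_{k,0}+y_{k,1}+y_{k,2}=3 .$$
We take the $y_{i,0}$ and $y_{i,1}$ as lattice coordinates. The right sides are positive on $P$, so at a vertex exactly two of $y_{i,0},y_{i,1},y_{i,2}$ vanish for each $i$. The linear parts of the vanishing functions form a block triangular unimodular matrix. All the $y_{i,j}$ equal $1$ at one point $o$. So $P$ is the anticanonical polytope of a smooth toric Fano manifold.

At the vertex $y^*$ where every $y_{i,1}$ and $y_{i,2}$ vanishes, we have $y^*_{1,0}=2^{k+1}-1$. Put $\lambda=1/(2\Lambda)\le1/(2n)$, and consider
$$P'=(1-\lambda)P+\lambda y^*\subset P .$$
Since $f$ is affine and $0\le f\le\Lambda$, we have $f((1-\lambda)y+\lambda y^*)\le f(y)+\frac12$ for $y\in P$. The probability measure $\Theta^{-1}e^{-f}dx$ therefore gives $P'$ mass at least $(1-\lambda)^ne^{-1/2}\ge1/(2\sqrt e)$. The function $y_{1,0}$ is nonnegative on $P$, has mean $1$, and is at least $\lambda y^*_{1,0}$ on $P'$. Hence
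$$1\ge\frac{2^{k+1}-1}{4\sqrt e\,\Lambda},\qquad\text{so}\qquad\Lambda\ge\frac{2^{k+1}-1}{7}\ge\frac{2^{k+1/2}}7 .$$
This settles $n=2k$. For $n=2k+1$ take the product with $\mathbb{CP}^1$, and for $n=1$ take $\mathbb{CP}^1$ itself.
\end{proof}

Since $|\nabla\sqrt f|\le1/2$ and $\min f\le n$, every compact soliton has diameter at least $2(\sqrt\Lambda-\sqrt n)$. So the examples in (b) also show that the diameter bound of Corollary \ref{cor-compact} is sharp up to the constant. The solitons in (c) have diameter exponentially large in $n$, whereas the K\"ahler--Einstein solitons have diameter $O(\sqrt n)$ by Myers' theorem.

\end{document}
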